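\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[height=22cm,width=16.5cm,hmarginratio={1:1}]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{dummy}{}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[dummy]{Example}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Aut}{Aut}
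\DeclareMathOperator{\DR}{DR}

\begin{document}

\title[A Witten--Kontsevich theorem for strata of differentials]{Generalized Kontsevich model at $r=0$, strata of differentials, and spin parity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Witten--Kontsevich theorem for strata of differentials. All $\psi$-integrals over all strata of holomorphic and residueless meromorphic differentials are computed by one solution of an explicit extension of the KP hierarchy, whose Lax operator is a deformation of $\log D$. The same hierarchy, with a different initial value, computes the integrals weighted by spin parity. The proof identifies the classes of these strata with the values at $r=0$ of the cohomological field theories of the singularities $A_{r-1}$ and $D_{r/2+1}$. It also gives closed formulas for the classes of the even and odd parts of the strata.
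\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Witten's conjecture \cite{Wit91}, proved by Kontsevich \cite{Kon92}, says that one solution of the KdV hierarchy contains all $\psi$-integrals over $\Mbar_{g,n}$. For the $r$-spin classes, KdV is replaced by the $r$-th Gelfand--Dickey hierarchy \cite{Wit93,FSZ10}, and Kontsevich's integral by the generalized Kontsevich model (GKM) with $V'(z)=z^r/r$. The other simple singularities lead to Drinfeld--Sokolov hierarchies \cite{GM05,FJR13}. Recently Guo, Ji, Yang and Zhang \cite{GJYZ26} used the spectral curve $x=V'(z)$, $y=z$ to describe the geometry of the GKM for polynomial potentials and for certain deformations of them.

We use these spectral curves to reach $r=0$, where $z^r/r$ turns into $\log z$ up to a constant. The geometry that appears there is that of the strata of differentials.

The classes of the strata can be computed recursively \cite{FP18,Sau19}, and so can their refinements by spin parity \cite{Won22,HPS25}. Integrals of a power of a single $\psi$-class were studied in \cite{CSS21}. Buryak, Rossi and Zvonkine \cite{BRZ24} showed that the residueless strata form a partial cohomological field theory (CohFT). They identified a reduction of its double ramification hierarchy, involving differentials with two zeros, with the KP hierarchy. Klompenhouwer and Velstra \cite{KV25} obtained the BKP hierarchy from the spin refinement. It was predicted in \cite{BRZ24} that an unknown parent hierarchy of KP computes all $\psi$-integrals over all residueless strata. We write down such a hierarchy and prove that it does so, both with and without parity.

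\subsection{Main results}
Fix $\ep\in\{1,2\}$. A \emph{type} of genus $g$ is a vector $\mu\in(\ep\ZZ\setminus\{-1\})^n$ with $n\geq1$, $2g-2+n>0$ and $\sum\mu_i=2g-2$. Its number of negative entries is denoted by $m$. Consider the smooth pointed curves carrying a differential with divisor $\sum\mu_ip_i$ and with all residues zero. For $\ep=1$, let
$$\sH_g(\mu)\in H^{2(g-1+m)}(\Mbar_{g,n})$$
be the class of the closure of this locus. For $\ep=2$, count each component with the sign $(-1)^{h^0}$ of the spin structure $\mathcal O(\sum\mu_ip_i/2)$. The generating series is
\begin{equation}\label{eq:F}
F=\sum_{g,n}\frac{(\ep\hbar^2)^g}{n!}\sum_{\mu,\,d_1,\dots,d_n}(-1)^{m-1}\int_{\Mbar_{g,n}}\sH_g(\mu)\prod_{i=1}^n\psi_i^{d_i}\,\prod_{i=1}^nt^{\mu_i}_{d_i}.
\end{equation}

Put $X=t^0_0$. Let $\mathcal P=\mathbb C[D^{\pm1}][\![\mathbf t,\hbar]\!]$ be the ring of symbols in $D=\hbar\pd_X$, with the product
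$$P\circ Q=\sum_{l\geq0}\frac{\hbar^l}{l!}\,\pd_D^lP\;\pd_X^lQ.$$
Juxtaposition denotes the commutative product of symbols. We write $P_+$ and $P_-$ for the parts with non-negative and negative powers of $D$, and $\res P$ for the coefficient of $D^{-1}$. Let $\mathfrak m$ be the ideal of series with no constant term in $(\mathbf t,\hbar)$. The commutator with $\log D$ is the derivation $\vartheta=\log(1+\hbar D^{-1}\pd_X)$. For $T\in\mathfrak m$ set
\begin{equation}\label{eq:exp}
e^{s(\log D+T)}:=D^s\sum_{l\geq0}\frac{s^l}{l!}\,(\vartheta+T\circ)^l(1).
\end{equation}
The sum converges, because $\vartheta$ and $T\circ$ raise the order defined by $\deg t^\mu_d=1$, $\deg\hbar=2$.

The unknowns of the hierarchy are $U,A\in\mathfrak m$, where $U$ contains only powers $D^i$ with $i\leq-2$. Let $\zeta$ be a scalar parameter. Put $e=0$ if $\mu\geq0$ and $e=1$ if $\mu<0$, and define
$$B^\mu_d=\frac1{(\mu+1)^{d+1}}\,[\zeta^{d+e}]\;e^{(\mu+1)(\log D+U+\zeta A)},\qquad \mu\in\ep\ZZ\setminus\{-1\},\quad d\geq0.$$
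The equations are
\begin{equation}\label{eq:hier}
\hbar\frac{\pd U}{\pd t^\mu_d}=\big[\log D+U,(B^\mu_d)_-\big],\qquad
\hbar\frac{\pd A}{\pd t^\mu_d}=\big[(B^\mu_d)_+,A\big].
\end{equation}

The first main result is the following.

\begin{maintheorem}\label{thm:main1}
The system \eqref{eq:hier} has a unique solution such that
$$U=0,\qquad A=X-\tfrac{\ep-1}{2}\,\hbar D^{-1}$$
when all times other than $X$ vanish. This solution satisfies
\begin{equation}\label{eq:twopoint}
\frac{\pd^2F}{\pd X\,\pd t^\mu_d}=\res B^\mu_d\qquad\text{for all }\mu,d.
\end{equation}
Together with the string equation, \eqref{eq:twopoint} determines every integral in \eqref{eq:F}.
\end{maintheorem}

For $\mu\geq0$ we have $B^\mu_0=\mathcal L^{\mu+1}/(\mu+1)$, where $\mathcal L=e^{\log D+U}=D+O(D^{-1})$. These flows are therefore KP flows for $\mathcal L$. For even $\mu$, the half-sum and half-difference of the cases $\ep=1,2$ give the integrals over the even and the odd components separately. Minimal strata require only the initial value; see Corollary~\ref{cor:minimal}.

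Theorem~\ref{thm:main1} rests on an identity of cohomology classes. Let $W^r$ be the CohFT of the singularity $A_{r-1}$ if $\ep=1$, and of $D_{r/2+1}$ if $\ep=2$, normalized as in \S\ref{sec:AD}. For $\ep=1$ it is Witten's $r$-spin class multiplied by $(-r)^{\deg}$. Put $\bar\mu_i=\mu_i$ if $\mu_i\geq0$, and $\bar\mu_i=\mu_i+r$ otherwise.

The second main result is the following.

\begin{maintheorem}\label{thm:main2}
Let $\mu$ be a type. For large $r\in\ep\ZZ$ the class $W^r_g(\bar\mu)$ is a rational function of $r$, regular at $r=0$, and
$$W^r_g(\bar\mu)\big|_{r=0}=(-1)^{m-1}\,\sH_g(\mu).$$
\end{maintheorem}

As a consequence, $\sH_g(\mu)$ is an explicit sum over stable graphs (Corollary~\ref{cor:closed}). The case $\ep=1$, $m=0$ of Theorem~\ref{thm:main2} was conjectured by Janda, Pandharipande, Pixton and Zvonkine \cite[Appendix]{PPZ19}, and an approach by logarithmic localization was announced in \cite{CJRS22}. Our argument covers that case, but we claim no priority for it. The cases with poles or with parity, and Theorem~\ref{thm:main1}, are new to our knowledge.

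Several ingredients come from earlier work.
\begin{itemize}
\item Graph sums attached to spectral curves are due to \cite{DOSS14,Eyn14}, and are used with Witten's class in \cite{DNOPS19,GJYZ26}.
\item Polynomiality in $r$ via critical points on a circle is from \cite{PPZ19}. A different separation of critical points is studied in \cite{GJ26}.
\item Extracting holomorphic strata from Pixton's formula goes back to \cite{FP18}. That recursion uses a simple pole, which is unavailable for even types; we use the hard Lefschetz theorem instead.
\item The stabilization of the genus zero theories of types $A$ and $D$ was studied in \cite{BDN21}. The symbol $\log D$ and Gelfand--Dickey hierarchies of complex order appear in \cite{KZ95}.
\end{itemize}
The preprints \cite{HPS25,KV25} are used only for $\ep=2$.

\subsection{Outline of the paper}
In \S\ref{sec:strata} we recall the results on strata that we need. In \S\ref{sec:AD} we express $W^r$ through graph sums over critical points, and in \S\ref{sec:circle} we evaluate the contribution of critical points lying on a circle. Theorem~\ref{thm:main2} is proved in \S\ref{sec:zero} and Theorem~\ref{thm:main1} in \S\ref{sec:hier}.

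\section{Review of the strata of differentials}\label{sec:strata}

This section collects two known results: the splitting of the strata, and their relation to Pixton's formula. Degrees of classes are complex degrees, and $\kappa_l=\pi_*\psi_{n+1}^{l+1}$. For a stable graph $\Gamma$ we write $\xi_\Gamma$ for the gluing map, and $g_v,n_v$ for the genus and valence of a vertex. We orient the edges arbitrarily. For a function $w$ on the edges, $(\pd w)_v$ is its sum over the outgoing edges minus its sum over the incoming edges.

\subsection{Splitting}
Set $\sH_g(\mu)=0$ if $\mu$ is not a type.

\begin{proposition}[\cite{BRZ24} for $\ep=1$, \cite{KV25} for $\ep=2$]\label{prop:split}
We have $\sH_g(0,\mu)=\pi^*\sH_g(\mu)$. The pull-back of $\sH_g(\mu)$ to a separating boundary divisor is
$$\sum_\alpha\sH_{g_1}(\mu_I,\alpha)\otimes\sH_{g_2}(\mu_{I^c},-2-\alpha).$$
\end{proposition}

\subsection{Star graphs and Pixton's formula}
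For $m\geq1$ define $\sM_g(\mu)$ in the same way as $\sH_g(\mu)$, but without conditions on the residues. It has degree $g$, and $\sM_0(\mu)=1$. By the residue theorem, $\sM_g(\mu)=\sH_g(\mu)$ when $m=1$.

A \emph{star graph} is a stable graph with a central vertex carrying all poles, in which every edge joins the center to another (outer) vertex. Its edges carry twists $j_e>0$ with $j_e\equiv1\bmod\ep$. Let $G$ be a family of classes indexed by the types with $m\geq1$, and $K$ a family indexed by the types with $m=0$. Define
$$(\cS_KG)_g(\mu)=\sum_{\Gamma,\,j}\frac{\prod_ej_e}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big[G_{g_0}(\mu_0,-j-1)\prod_{v\text{ outer}}K_{g_v}(\mu_v,j-1)\Big].$$
Here an edge contributes the entry $-j_e-1$ at the center and $j_e-1$ at its outer end. The sum includes the graph with no edges. Coloring the outer vertices with two colors shows that
\begin{equation}\label{eq:comp}
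\cS_K\,\cS_{K'}=\cS_{K+K'}.
\end{equation}

For large $N\in\ep\ZZ$ consider the degree $g$ part of
\begin{equation}\label{eq:pixton}
\ep^{-g}\sum_{\Gamma,\,w}\frac{(\ep/N)^{h^1(\Gamma)}}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big[\prod_ve^{-\frac{\kappa_1}2}\prod_ie^{\frac{(\mu_i+1)^2}{2}\psi_i}\prod_e\frac{1-e^{-w_e(N-w_e)(\psi_e+\psi'_e)/2}}{\psi_e+\psi'_e}\Big].
\end{equation}
The sum is over all stable graphs and all integers $0\leq w_e<N$ such that $w_e\equiv1\bmod\ep$ and
$$(\pd w)_v\equiv2g_v-2+n_v-\sum_{i\in v}(\mu_i+1)\mod N.$$
This class is a polynomial in $N$. Denote its constant term by $\DR_g(\mu)$.

\begin{theorem}\label{thm:star}
On types with $m\geq1$ we have $\DR=\cS_\sH\sM$.
\end{theorem}

For $\ep=1$ this is Conjecture~A of \cite[Appendix]{FP18}, proved in \cite{HS21,BHPSS23}. For $\ep=2$ it is Conjecture~2.5 of \cite{CSS21}, proved in \cite{HPS25}.

\section{Singularities of types $A$ and $D$ and their graph sums}\label{sec:AD}

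In this section we fix the normalization of $W^r$ and write its shifts as sums over critical points.

\subsection{The cohomological field theories}
Let $r\in\ep\ZZ$, $r\geq6$, and let $\cX_r$ be the space of functions
$$x(z)=\frac{z^r}r+\sum_{0\leq a\leq r-2,\ \ep\mid a}c_az^a+(\ep-1)\,c_*^2z^{-2}.$$
The coordinate $c_*$ is present only for $\ep=2$. Tangent vectors are multiplied through their values at the critical points $p$ of $x$, and the metric is $\eta(f,f')=\sum_pf(p)f'(p)/x''(p)$. This is the Frobenius manifold of $A_{r-1}$ for $\ep=1$, and of $D_{r/2+1}$ for $\ep=2$ \cite{DVV91}.

Put $\lambda=(rx)^{1/r}=z+O(z^{-1})$, and let $[\,\cdot\,]_+$ be the polynomial part at infinity. A flat frame is
$$\phi_a=\frac{\pd_z[\lambda^{a+1}]_+}{a+1}=z^a+\cdots,\qquad\phi_*=2c_*z^{-2}.$$
We have $\eta(\phi_a,\phi_b)=\delta_{a+b,r-2}$ and $\eta(\phi_a,\phi_*)=0$. The flat coordinates are polynomials in the $c$'s that vanish at $c=0$. Multiplication $\mathcal U$ by the Euler field has the critical values as eigenvalues. The grading operator is $\Theta\phi_a=(\frac{a+1}r-\frac12)\phi_a$, $\Theta\phi_*=0$.

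There is a CohFT $W^r$ with unit $\phi_0$ and genus zero part $\cX_r$, such that $W^r_g(\phi_{a_1},\dots,\phi_{a_n})$ has pure degree
\begin{equation}\label{eq:deg}
\frac{(r-2)(g-1)+\sum a_i}{r}.
\end{equation}
Here $\phi_*$ counts as $a=r/2-1$, and the class is zero if \eqref{eq:deg} is not an integer. For $\ep=1$ it is Witten's class \cite{PPZ15} times $(-r)^{\deg}$. For $\ep=2$ it is the FJRW class of $u^{r/2}v+v^2$ \cite{FJR13}, after rescaling the metric and the cohomological degree.

For $x\in\cX_r$ with flat coordinate vector $s$, the shifted CohFT is
$$W^{r,x}_g(\,\cdot\,)=\sum_l\frac1{l!}\,\pi_*W^r_g(\,\cdot\,,s^{\otimes l}).$$
The sum is finite by \eqref{eq:deg}, so $W^{r,x}$ is a polynomial in the $c$'s.

\subsection{Graph sums}
Let $x$ be holomorphic near a finite set $P$ of simple critical points. If $\ep=2$, assume that $x$ is even, $P=-P$ and $0\notin P$. For $p\in P$ define the formal Gaussian integral
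$$\la f\ra_p=\sqrt{\frac{x''(p)}{2\pi\psi}}\int f(z)\,e^{-(x(z)-x(p))/\psi}dz=f(p)+O(\psi).$$
It satisfies
\begin{equation}\label{eq:parts}
\la x'f\ra_p=\psi\la f'\ra_p.
\end{equation}
Write $\la1\ra_p=\exp(-\sum_{l\geq1}\gamma_l\psi^l)$ and set $\mathsf K_p=\exp(\sum\gamma_l\kappa_l)$. For $p,q\in P$ put
$$\mathsf E_{p,q}(\psi,\psi')=\frac{\delta_{p,q}\,x''(p)-\la b\ra_{p,q}}{\psi+\psi'},\qquad b(z_1,z_2)=\frac{x'(z_1)-x'(z_2)}{z_1-z_2}.$$
Here $z_1$ is integrated at $p$ with parameter $\psi$, and $z_2$ at $q$ with parameter $\psi'$. For $p\neq q$, \eqref{eq:parts} gives the Bergman kernel:
\begin{equation}\label{eq:berg}
\mathsf E_{p,q}=\big\la(z_1-z_2)^{-2}\big\ra_{p,q}.
\end{equation}
For $p=q$ the quotient is also a power series. When $x$ is a generic polynomial, this is the symplectic condition for the $R$-matrix found in the next proof. The general case follows, since each coefficient depends on a finite jet of $x$ at $p$.

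For functions $f_i$, assumed even if $\ep=2$, define
\begin{multline*}
\Omega^{x,P}_g(f_1,\dots,f_n)=\sum_\Gamma\sum_{p:V(\Gamma)\to P}\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big[\prod_v\ep^{-g_v}x''(p_v)^{g_v-1}\mathsf K_{p_v}\\
\times\prod_i\la f_i\ra_{p_{v(i)}}(\psi_i)\prod_{e=(v,v')}\frac1\ep\sum_{\omega^\ep=1}\mathsf E_{p_v,\,\omega p_{v'}}(\psi_e,\psi'_e)\Big].
\end{multline*}
We omit $P$ when it consists of all critical points. The definition gives two scaling rules for the part of degree $d$:
\begin{gather}
\Omega^{cx,P}_g=c^{\,g-1-d}\,\Omega^{x,P}_g,\label{eq:sc1}\\
\Omega^{x,P}_g(z^{b_1},\dots,z^{b_n})=\rho^{(k-2)(g-1)+\sum b_i-kd}\,\Omega^{\bar x,P/\rho}_g(z^{b_1},\dots,z^{b_n})
\quad\text{if }x(z)=\rho^k\bar x(z/\rho).\label{eq:sc2}
\end{gather}

\begin{proposition}\label{prop:GT}
Let $x\in\cX_r$ have simple critical points, with $c_*\neq0$ if $\ep=2$. Then $W^{r,x}=\Omega^x$ on tangent vectors.
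\end{proposition}

\begin{proof}
By continuity we may assume that $\mathcal U$ has distinct eigenvalues. Teleman's theorem \cite{Tel12}, in the form given in \cite{PPZ15}, says that $W^{r,x}$ is obtained from its degree zero part by the action of an $R$-matrix. This matrix is the unique solution of
$$R_0=1,\qquad[R_{l+1},\mathcal U]=(l+\Theta)R_l.$$

We claim that $R^{-1}(\psi)\phi$ has the value $\la\phi\ra_p$ at $p$. We have $\psi^2\pd_\psi\la\phi\ra_p=\la(x-x(p)-\psi/2)\phi\ra_p$. The recursion is therefore equivalent to
\begin{equation}\label{eq:Rcheck}
\la x\phi-\mathcal U\phi\ra_p=\psi\,\la(\Theta+\tfrac12)\phi\ra_p.
\end{equation}
Put $f_a=[\lambda^{a+1}]_+/r$ and $f_*=-c_*/z$. For every index $\alpha$, the function $x\phi_\alpha-x'f_\alpha$ is $O(z^{r-2})$ at infinity. For $\ep=1$ it is a polynomial; for $\ep=2$ it is even and $O(z^{-2})$ at zero. So it is a tangent vector, and its values at the critical points show that it is $\mathcal U\phi_\alpha$. Since $f'_\alpha=(\Theta+\frac12)\phi_\alpha$, equation \eqref{eq:Rcheck} follows from \eqref{eq:parts}.

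The idempotents correspond to the orbits $\{\omega p:\omega^\ep=1\}$ and have norm $\ep/x''(p)$. A vertex thus has weight $(x''(p)/\ep)^{g_v-1}$ per orbit, that is, $\ep^{-g_v}x''(p)^{g_v-1}$ per point. The translation by $\psi(1-\la1\ra_p)$ gives $\mathsf K_p$.

Finally, $\eta^{-1}$ is the average of $b(z_1,\omega z_2)$ over $\omega^\ep=1$. Indeed, this average equals
$$\frac{z_1^{\ep-1}x'(z_1)-z_2^{\ep-1}x'(z_2)}{z_1^\ep-z_2^\ep}.$$
It is a tangent vector in each variable, and its value at $(p,q)$ is $\delta_{p^\ep,q^\ep}\,x''(p)/\ep$. This gives the edge factor.
\end{proof}

\begin{corollary}\label{cor:poly}
For non-negative $b_i\in\ep\ZZ$, the class $\Omega^x_g(z^{b_1},\dots,z^{b_n})$ is a polynomial in the coefficients of $x\in\cX_r$. Let $W^r_g(b)$ be its value at $x=z^r/r$. This value has pure degree $((r-2)(g-1)+\sum b_i)/r$, and it equals the part of that degree for every $x$. If all $b_i\leq r-2$, then $W^r_g(b)=W^r_g(\phi_{b_1},\dots,\phi_{b_n})$.
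\end{corollary}

\begin{proof}
Using \eqref{eq:parts}, we can replace $z^b$ by a combination of the $\phi_\alpha$ with coefficients polynomial in $\psi$ and the $c$'s. Proposition~\ref{prop:GT} then gives a polynomial in the $c$'s. It is even in $c_*$, because it depends only on $x$.

Give $c_a$ and $c_*^2$ the positive weights $r-a$ and $r+2$. By \eqref{eq:sc2}, the part of degree $d$ is homogeneous of weight $(r-2)(g-1)+\sum b_i-rd$. The remaining claims follow.
\end{proof}

\section{Critical points on a circle}\label{sec:circle}

In this section we compute the graph sum for $x'=z^{k-1}(1-z^N)$, restricted to the $N$-th roots of unity. One specialization of the result is $W^r$, and another is Pixton's formula.

\subsection{Sums over weightings}
The following lemma is due to Pixton \cite[Appendix]{JPPZ17} for the dependence on $N$. For the dependence on $\alpha$ it is due to Pixton and Zagier and to Spelier; see \cite{Spe24}. We include a short proof.

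\begin{lemma}\label{lem:lattice}
Let $\Gamma$ be a connected graph, let $\alpha\in\ZZ^{V(\Gamma)}$ have sum zero, and let $f$ be a polynomial in the $w_e$. Then
$$N^{-h^1(\Gamma)}\sum_{0\leq w_e<N,\ \pd w\equiv\alpha\bmod N}f(w)$$
is a polynomial in $N$ for large $N$. Its constant term is a polynomial in $\alpha$.
\end{lemma}

\begin{proof}
Let $G_\Gamma(\alpha)$ be the sum of $\exp(\sum w_ey_e)$ over the same $w$. We prove the claim for all Taylor coefficients in $y$ of $N^{-h^1}G_\Gamma(\alpha)$, by induction on $h^1$.

For a tree and large $N$, each $w_e$ equals $L_e(\alpha)$ or $L_e(\alpha)+N$, where $L_e$ is a linear form. The claim is then clear.

In general, raising $w_e$ by one modulo $N$ gives
$$G_\Gamma(\alpha)-e^{y_e}G_\Gamma(\alpha-\pd e)=(1-e^{Ny_e})\,G_{\Gamma\setminus e}(\alpha).$$
Applying this identity successively along a cycle $C$, we obtain
$$\Big(1-e^{\sum_{e\in C}\pm y_e}\Big)G_\Gamma(\alpha)=\sum_{e\in C}\pm\,e^{l_e(y)}(1-e^{Ny_e})\,G_{\Gamma\setminus e}(\alpha+\alpha_e).$$
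The linear forms $l_e$ and the vectors $\alpha_e$ do not depend on $N$ or $\alpha$. After division by $N^{h^1(\Gamma)}$, the right side has the required property by induction. The factor on the left is a unit times a nonzero linear form, so dividing by it preserves the property.
\end{proof}

\subsection{The graph sum}
Let $k,N\in\ep\ZZ$ and $N>0$. Define $\chi(\ell)$ by $\chi(0)=0$ and $\chi'(\ell)=e^{k\ell}(e^{N\ell}-1)/N$, and set
$$E_u[f]=\frac1{\sqrt{2\pi u}}\int f(\ell)\,e^{-\chi(\ell)/u}d\ell.$$
Define $\mathsf K$ from $E_u[e^\ell]$ as $\mathsf K_p$ was defined from $\la1\ra_p$. With $s=\ell_1-\ell_2$, put
\begin{gather*}
h_w(s)=\frac{Ne^{ws}}{e^{Ns}-1}-\frac1s,\\
Q(w;u,u')=\frac{1-E_uE_{u'}\big[(\chi'(\ell_1)-\chi'(\ell_2))/s\big]}{u+u'}-E_uE_{u'}\big[h'_w(s)\big].
\end{gather*}
The coefficients of $E_u[e^{c\ell}]$, $\mathsf K$ and $Q$ are polynomials in $N,k,c,w$.

For $a\in(\ep\ZZ)^n$, let $\sP^d_g(a;N,k)$ be the degree $d$ part of
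\begin{equation}\label{eq:P}
\ep^{-g}\sum_{\Gamma,\,w}\frac{(\ep/N)^{h^1(\Gamma)}}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big[\prod_v\mathsf K\,\prod_iE_{\psi_i}\big[e^{(a_i+1)\ell}\big]\prod_eQ(w_e;\psi_e,\psi'_e)\Big]'.
\end{equation}
As before, $0\leq w_e<N$ and $w_e\equiv1\bmod\ep$. The prime means that a monomial with degree $d_v$ at each vertex $v$ is kept only if
\begin{equation}\label{eq:cong}
(\pd w)_v\equiv\alpha_v:=2g_v-2+n_v-\sum_{i\in v}(a_i+1)+k(d_v+1-g_v)\mod N.
\end{equation}

\begin{proposition}\label{prop:circle}
Let $x'=z^{k-1}(1-z^N)$ and $P=\{p:p^N=1\}$.
\begin{enumerate}
\item The degree $d$ part of $\Omega^{x,P}_g(z^{a_1},\dots,z^{a_n})$ is $(-1)^{g-1-d}N^{g-d}\,\sP^d_g(a;N,k)$.
\item For fixed $a,k$ and large $N$, the class $\sP^d_g(a;N,k)$ is a polynomial in $N$. It vanishes unless $\sum a_i=2g-2+k(d+1-g)$. It remains a polynomial if $N$ is added to some of the $a_i$.
\item Let $\mu$ be a type. The constant term in $N$ of $\sP^g_g(\mu_1+k,\mu_2,\dots,\mu_n;N,k)$ is a polynomial in $k$. Its value at $k=0$ is $\DR_g(\mu)$.
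\end{enumerate}
\end{proposition}

\begin{proof}
(1) Near $p$ put $z=pe^\ell$. Then $dx/d\ell=-Np^k\chi'(\ell)$ and $x''(p)=-Np^{k-2}$. Hence
$$\la f\ra_p=E_u[e^\ell f(pe^\ell)],\qquad u=-\psi/(Np^k).$$
For an edge write $z_1=pe^{\ell_1}$, $z_2=qe^{\ell_2}$ and $\beta_i=z_ix'(z_i)$. We have
$$z_1z_2\,b=(\beta_1-\beta_2)\frac{z_2}{z_1-z_2}-\beta_2,\qquad
\frac{z_2}{z_1-z_2}=\frac{\delta_{p,q}}s+\frac1N\sum_{w=0}^{N-1}\Big(\frac pq\Big)^wh_w(s).$$
Integration by parts kills the term $\beta_2$, and turns $(\beta_1-\beta_2)h_w$ into $(\psi+\psi')h'_w$. Since $\delta_{p,q}=\frac1N\sum_w(p/q)^w$, we get
$$\mathsf E_{p,q}=\frac1{Npq}\sum_{w=0}^{N-1}\Big(\frac pq\Big)^wQ(w;u,u').$$
For $\ep=2$, averaging over $\pm q$ keeps exactly the odd $w$.

A monomial of degree $d_v$ at $v$ carries the power $p_v^{(\pd w)_v-\alpha_v}$. Summing over $p_v$ gives a factor $N$ and imposes \eqref{eq:cong}. For a graph with vertex set $V$ and edge set $E$, the remaining constants are
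$$\prod_v\ep^{-g_v}(-N)^{g_v-1}\cdot(-N)^{|E|-d}\,N^{|V|-|E|}=(-1)^{g-1-d}N^{g-d}\,\ep^{-g}(\ep/N)^{h^1}.$$

(2) We have $\sum_v\alpha_v=2g-2-\sum a_i+k(d+1-g)$. If this integer is nonzero, then \eqref{eq:cong} has no solution for large $N$. Otherwise write $w_e=\ep w'_e+\ep-1$. For $\ep=2$, both $\alpha_v$ and $(\pd w)_v$ have the parity of the number of half-edges at $v$. So \eqref{eq:cong} becomes $\pd w'\equiv\alpha'\bmod N/\ep$, with $\alpha'$ integral and affine in $\alpha$. Now apply Lemma~\ref{lem:lattice}. Adding $N$ to $a_i$ leaves \eqref{eq:cong} unchanged and changes the leg factor polynomially.

(3) Here $\alpha$ is affine in $k$ and has sum zero, so polynomiality follows from Lemma~\ref{lem:lattice}. By the same lemma, the constant term is unchanged if we set $N=0$ inside the brackets in \eqref{eq:P} and \eqref{eq:pixton}. At $N=k=0$ we have $\chi=\ell^2/2$ and $h_w=(e^{ws}-1)/s$. Therefore
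$$E_u[e^{c\ell}]=e^{c^2u/2},\qquad\mathsf K=e^{-\kappa_1/2},\qquad Q=\frac{1-e^{w^2(u+u')/2}}{u+u'}.$$
These are the factors of \eqref{eq:pixton} at $N=0$, and the congruences agree at $k=0$.
\end{proof}

From now on put
$$\sigma=1\ \text{ if }\ep=1,\qquad\sigma=-2\ \text{ if }\ep=2.$$
The function $z^r/r-z^\sigma/\sigma$ lies in $\cX_r$, and its critical points are the $N$-th roots of unity with $N=r-\sigma$. For a type $\mu$ and large $r$, Corollary~\ref{cor:poly}, \eqref{eq:sc1} and Proposition~\ref{prop:circle} give
\begin{equation}\label{eq:Wcircle}
W^r_g(\bar\mu)=N^{1-m}\,\sP^{g-1+m}_g(\bar\mu;N,\sigma),\qquad N=r-\sigma.
\end{equation}
At a pole $\bar\mu_i=(\mu_i+\sigma)+N$, so the right side is a Laurent polynomial in $N$. Thus $W^r_g(\bar\mu)$ is rational in $r$ and regular at $r=0$. We denote its value there by $\cW_g(\mu)$.

\section{Strata of differentials as the value at $r=0$}\label{sec:zero}

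In this section we prove Theorem~\ref{thm:main2}. We first derive a relation for $\cW$ by sending a circle of critical points to infinity. We then compare this relation with Theorem~\ref{thm:star}.

\subsection{A star graph relation}

\begin{proposition}\label{prop:relation}
Let $(-2,a_1,\dots,a_n)$ be a type of genus $g$ with all $a_i\geq0$. Then
$$\cW_g(-2,a)=(\cS_\cW\DR)_g(-2,a).$$
\end{proposition}

\begin{proof}
Fix $k\in\ep\ZZ$ with $k\geq2g+6$. For large $N\in\ep\ZZ$, $\delta\neq0$ and large $|\rho|$, let
$$x'=x_0'\cdot\big(1-(z/\rho)^N\big),\qquad x_0=\frac{z^k}k-\delta\,\frac{z^\sigma}\sigma\in\cX_k.$$
The critical points of $x$ form two sets, $P_0=\{z^{k-\sigma}=\delta\}$ and $P_\infty=\{z^N=\rho^N\}$. Let $Z$ be the degree $g$ part of $\Omega^x_g(z^{k-2},z^{a_1},\dots,z^{a_n})$. We compute the coefficient of $\rho^0$ in the Laurent expansion of $Z$ at $\rho=\infty$ in two ways.

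\emph{Step 1: the coefficient vanishes.} We have $x=-\rho^{-N}\tilde x$, where $\tilde x\in\cX_{k+N}$ has coefficients polynomial in $\delta$ and $\rho^N$. By \eqref{eq:sc1} and Corollary~\ref{cor:poly}, $Z$ is $\rho^N$ times a polynomial in $\rho$. Its coefficient of $\rho^0$ is therefore zero.

\emph{Step 2: separating the two sets.} By \eqref{eq:berg}, an edge joining $p\in P_0$ to $q\in P_\infty$ has the convergent expansion
$$\sum_{j>0,\ j\equiv1\bmod\ep}j\,\la z^{j-1}\ra_p\,\la z^{-j-1}\ra_q.$$
Contract all other edges. This expresses $Z$ as the degree $g$ part of
\begin{equation}\label{eq:bip}
\sum_{\Gamma,\,j}\frac{\prod_ej_e}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big[\prod_{v\in V_0}\Omega^{x,P_0}_{g_v}\prod_{v\in V_\infty}\Omega^{x,P_\infty}_{g_v}\Big].
\end{equation}
The sum is over bipartite stable graphs with vertex set $V_0\sqcup V_\infty$. An edge inserts $z^{j_e-1}$ at its end in $V_0$ and $z^{-j_e-1}$ at its end in $V_\infty$. Write $b_v$ for the list of exponents inserted at $v$, and $|b_v|$ for their sum.

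A factor with $v\in V_0$ equals $\Omega^{x_0}_{g_v}+O(\rho^{-N})$. By \eqref{eq:sc2}, the degree $d_v$ part of a factor with $v\in V_\infty$ has the form
$$\rho^{\nu_v}\,G_v(\delta\rho^{\sigma-k}),\qquad\nu_v=(k-2)(g_v-1)+|b_v|-kd_v.$$
Here $G_v$ is a power series, and $G_v(0)$ is the class computed in Proposition~\ref{prop:circle}(1).

We have $\sum\nu_v\leq C-\sum j_e$, with $C$ independent of $N$ and $j$. Take $N>C$. Then only the finitely many terms with $\sum j_e\leq C$ contribute to the coefficient of $\rho^0$, and the errors $O(\rho^{-N})$ do not contribute. By Corollary~\ref{cor:poly}, the coefficient is a polynomial in $\delta$. It vanishes for all $\delta\neq0$, and hence also at $\delta=0$.

At $\delta=0$ only the terms with $\sum\nu_v=0$ remain. For large $N$ this condition is automatic, since $G_v(0)=0$ unless $\nu_v=0$, by Proposition~\ref{prop:circle}(2). We obtain, for all large $N$,
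\begin{equation}\label{eq:rel}
0=\sum\frac{\prod_ej_e}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big[\prod_{v\in V_0}W^k_{g_v}(b_v)\prod_{v\in V_\infty}(-1)^{g_v-1-d_v}N^{g_v-d_v}\,\sP^{d_v}_{g_v}(b_v;N,k)\Big].
\end{equation}
The sum runs over a finite set of data $(\Gamma,j,(d_v))$ of total degree $g$, and this set does not depend on $N$.

\emph{Step 3: the constant term in $N$.} For $v\in V_0$, the class $W^k_{g_v}(b_v)$ has degree $g_v-1+\iota_v$, where
$$\iota_v=\frac{|b_v|-2g_v+2}{k}.$$
It vanishes unless $\iota_v$ is an integer. Since $|b_v|\geq0$ and $k>2g-2$, we may assume $\iota_v\geq0$.

Both the total degree and the genus of $\Gamma$ equal $g$:
$$g=\sum_{V_0}(g_v-1+\iota_v)+\sum_{V_\infty}d_v+|E|=\sum_vg_v+|E|-|V_0|-|V_\infty|+1.$$
It follows that the exponent of $N$ in a term of \eqref{eq:rel} is
$$\sum_{V_\infty}(g_v-d_v)=|V_\infty|-1+\sum_{V_0}\iota_v.$$

The only term with $V_\infty=\emptyset$ is $W^k_g(k-2,a)$. Every other term is a polynomial in $N$. Its constant term vanishes unless $V_\infty$ is a single vertex $v_0$, all $\iota_v=0$, and $d_{v_0}=g_0$. In that case each $b_v$ with $v\in V_0$ is a type without poles. The leg with exponent $k-2>2g-2$ must then lie on $v_0$. So $\Gamma$ is a star graph, and the sign at $v_0$ is $-1$. The constant term of \eqref{eq:rel} reads
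$$W^k_g(k-2,a)=\sum_{\text{stars}}\frac{\prod_ej_e}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big[\sP^{g_0}_{g_0}(b_{v_0};N,k)\big|_{N=0}\prod_{v\text{ outer}}W^k_{g_v}(b_v)\Big].$$

This holds for all large $k\in\ep\ZZ$. By \eqref{eq:Wcircle} and Proposition~\ref{prop:circle}(3), both sides are rational in $k$ and regular at $k=0$. Setting $k=0$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}

\emph{Types without poles.} Put $\Delta=\cW+\sH$ on these types. We show that $\Delta_g(\mu)=0$, by induction on $g\geq1$ and, for fixed $g$, on $n$.

Proposition~\ref{prop:relation}, Theorem~\ref{thm:star} and \eqref{eq:comp} give
$$\cW_g(-2,a)=(\cS_\Delta\sM)_g(-2,a).$$
By induction on the genus, a star graph with edges contributes only if it has one outer vertex, of genus $g$, joined by one edge to a center of genus zero. Label the pole by $0$, and write $|a_I|=\sum_{i\in I}a_i$. Then
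\begin{equation}\label{eq:tails}
\cW_g(-2,a)-\sH_g(-2,a)=\sum_{I:\,|a_I|\geq2}(|a_I|-1)\;\xi_{\{0\}\cup I\,*}\,\Delta_g(|a_I|-2,a_{I^c}).
\end{equation}
Here $\xi_J$ is the inclusion of the divisor with a rational tail carrying the markings $J$.

Take $a=(2,\mu_1,\dots,\mu_n)$, and label the marking of order $2$ by $\bullet$. Restrict \eqref{eq:tails} to the divisor with tail $\{0,\bullet\}$. This divisor is a copy of $\Mbar_{g,n+1}$, and we label its node by $\bullet$.

The left side restricts to zero. Indeed, $W^r_0(\phi_{r-2},\phi_2,\,\cdot\,)$ and $\sH_0(-2,2,-2)$ are classes of positive degree on the point $\Mbar_{0,3}$.

On the right side, the divisors with $\bullet\notin I$ are disjoint from the chosen one. The term $I=\{\bullet\}$ gives $-\psi_\bullet\Delta_g(0,\mu)=-\psi_\bullet\,\pi^*\Delta_g(\mu)$. The remaining intersections are transverse. Hence
$$\psi_\bullet\,\pi^*\Delta_g(\mu)=\sum_{\emptyset\neq J\subset\{1,\dots,n\}}(|\mu_J|+1)\;\xi_{\{\bullet\}\cup J\,*}\,\Delta_g(|\mu_J|,\mu_{J^c}).$$
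The terms in which $J$ has at least two elements vanish by induction on $n$. The others are supported on divisors where $\psi_\bullet=0$. Multiplying by $\psi_\bullet$ and forgetting the marking $\bullet$, we get
$$\kappa_1\cdot\Delta_g(\mu)=0.$$

The class $\kappa_1$ is ample on the projective orbifold $\Mbar_{g,n}$ \cite{Cor93}. Also $\Delta_g(\mu)\in H^{2g-2}$, and $2g-2<3g-3+n$. By the hard Lefschetz theorem, $\Delta_g(\mu)=0$.

\emph{Types with poles.} We first check that $\sH_{c+1}(c,c)\neq0$ for every $c\geq0$ in $\ep\ZZ$. Restrict this class to the stratum with $c+1$ elliptic tails on a rational component that carries both markings. By Proposition~\ref{prop:split}, the restriction is $\pm\sH_0(c,c,-2,\dots,-2)\otimes1$. This is, up to sign, an effective cycle, because all genus zero spin structures are even. It is nonzero, as the differential $d\big(1/(1-z^{c+1})\big)$ shows.

Now let $\mu$ have $m\geq1$ poles. At each pole $\mu_i=-c_i-2$, glue a curve of genus $c_i+1$ with type $(c_i,c_i)$ along its first marking. This gives a type $\mu^+$ without poles, of some genus $g^+$, and a gluing map $\xi$.

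For large $r$, the integrality of \eqref{eq:deg} forces the state $\phi_{c_i}$ on the new side of each node. Its dual is $\phi_{\bar\mu_i}$. The splitting axiom at $r=0$ and Proposition~\ref{prop:split} give
$$\xi^*\cW_{g^+}(\mu^+)=\cW_g(\mu)\otimes\bigotimes_i\cW_{c_i+1}(c_i,c_i),\qquad
\xi^*\sH_{g^+}(\mu^+)=\sH_g(\mu)\otimes\bigotimes_i\sH_{c_i+1}(c_i,c_i).$$
We know that $\cW=-\sH$ on types without poles, and the last $m$ factors are nonzero. Therefore $\cW_g(\mu)=(-1)^{m-1}\sH_g(\mu)$. \qed

\subsection{A closed formula}
Theorem~\ref{thm:main2} and \eqref{eq:Wcircle} give the following.

\begin{corollary}\label{cor:closed}
For every type $\mu$,
$$\sH_g(\mu)=\sigma^{1-m}\;\sP^{g-1+m}_g(\bar\mu;N,\sigma)\big|_{N=-\sigma},$$
where $r=N+\sigma$ in $\bar\mu$, and the polynomial valid for large $N$ is evaluated at $N=-\sigma$.
\end{corollary}

At this value $\chi'=(e^{\sigma\ell}-1)/\sigma$. The leg and vertex factors are then Stirling series, given in terms of Bernoulli polynomials by
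$$E_u[e^{c\ell}]=\exp\sum_{l\geq1}\frac{(-1)^{l+1}B_{l+1}(c/\sigma)}{l(l+1)}(\sigma^2u)^l.$$

\begin{example}
For $g=2$ and $\mu=(2)$ the formula gives
\begin{align*}
\ep=1:&\quad\tfrac{37}{12}\psi-\tfrac1{12}\kappa_1-\tfrac1{12}\delta_0-\tfrac{13}{12}\delta_1=3\psi-\lambda_1-\delta_1,\\
\ep=2:&\quad-\tfrac{47}{12}\psi+\tfrac{11}{12}\kappa_1-\tfrac1{12}\delta_0-\tfrac1{12}\delta_1=-(3\psi-\lambda_1-\delta_1).
\end{align*}
We used $\kappa_1=12\lambda_1-\delta_0-\delta_1+\psi$ and $10\lambda_1=\delta_0+2\delta_1$. The result is the Weierstrass divisor, whose spin structure is odd.
\end{example}

\section{The integrable hierarchy}\label{sec:hier}

In this section we pass to $r=0$ in the Lax equations of types $A$ and $D$, and prove Theorem~\ref{thm:main1}.

\subsection{The generalized Witten conjecture}
Let
$$F^r=\sum_{g,n}\frac{(\ep\hbar^2)^g}{n!}\sum_{a_i,\,d_i}\int_{\Mbar_{g,n}}W^r_g(a_1,\dots,a_n)\prod_i\psi_i^{d_i}\prod_it^{a_i}_{d_i},$$
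where $0\leq a_i\leq r-2$ and $\ep\mid a_i$. The times of $\phi_*$ are set to zero. For $\ep=1$, the series $\hbar^{-2}F^r(\hbar\mathbf t)$ is the free energy of the GKM with $V'=z^r/r$, in the times given by $t^a_d=T_{rd+a+1}\prod_{l=0}^d(a+1+lr)$; see \cite{GJYZ26}.

\begin{theorem}\label{thm:witten}
There is $L\in D^r+\mathfrak m$ such that, with $B^{a,r}_d=L^{d+(a+1)/r}\big/\prod_{l=0}^d(a+1+lr)$,
$$\hbar\frac{\pd L}{\pd t^a_d}=\big[(B^{a,r}_d)_+,L\big],\qquad\frac{\pd^2F^r}{\pd X\,\pd t^a_d}=\res B^{a,r}_d.$$
When all times other than $X$ vanish, $L=D^r+r\big(X-\frac{\ep-1}2\hbar D^{-1}\big)$.
\end{theorem}

For $\ep=1$ this is Witten's $r$-spin conjecture \cite{Wit93,FSZ10}, and $L$ is a differential operator. For $\ep=2$ it is the corresponding theorem in type $D$ \cite{GM05,FGM10,FJR13}, in the scalar Lax form of \cite{LWZ11}. There
$$L=D^r+\frac12\sum_{i=1}^{r/2}D^{-1}\circ\big(u_i\circ D^{2i-1}+D^{2i-1}\circ u_i\big).$$
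The additional field of that hierarchy is odd under $c_*\mapsto-c_*$, so it vanishes with the times of $\phi_*$. In both cases the initial value comes from the string equation.

The references use various scalings. Ours is fixed by the genus zero theory of $\cX_r$, together with the genus one identity
$$\res B^{0,r}_2\big|_{\mathbf t=0}=\frac{r-\sigma}{24}\,\hbar^2=\ep\hbar^2\,\frac{\dim\cX_r}{24}.$$

\subsection{Proof of Theorem~\ref{thm:main1}}

\emph{Step 1: Lax equations with $r$ as a variable.} Let $\mathcal O$ be the ring of rational functions of $r$ that are regular at $r=0$. We work in $\mathcal O[D^{\pm1},\zeta^{\pm1}][\![\mathbf t,\hbar]\!]$, where $\zeta$ stands for $D^{-r}$. That is, we define the product $\circ$ using $\pd_D\zeta=-r\zeta D^{-1}$. At $r=0$ the element $\zeta$ is central.

The series \eqref{eq:exp} is the solution of $\pd_sE=(\log D+T)\circ E$ with $E(0)=1$. It is therefore a one-parameter group in $s$. For integers $l,j$ and $s=lr+j$, we read $D^s$ as $\zeta^{-l}D^j$.

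Take $U,A\in\mathfrak m$ independent of $\zeta$, with $U$ of order at most $-2$, and put
$$L=\zeta^{-1}(1+rU)+rA.$$
By \eqref{eq:exp}, the equation $e^{r(\log D+T)}=L$ reads
$$T+\sum_{l\geq2}\frac{r^{l-1}}{l!}(\vartheta+T\circ)^{l-1}(T)=U+\zeta A.$$
It can be solved order by order. It has a unique solution $T\in\mathfrak m$, with coefficients in $\mathcal O$, and $T=U+\zeta A$ at $r=0$.

Fix $\mu$ and $d$, put $j=\mu+1$, and let $e\in\{0,1\}$ be as in the introduction. Define
$$B=\frac{e^{((d+e)r+j)(\log D+T)}}{\prod_{l=e}^{d+e}(j+lr)}=\sum_l\zeta^lB_l.$$
Since $j\neq0$, its coefficients lie in $\mathcal O$. It commutes with $L$, and at $r=0$ we have $B_0=B^\mu_d$. Set
$$B_+=\sum_{l<0}\zeta^lB_l+(B_0)_+,\qquad B_-=B-B_+,\qquad\res B=\res B_0.$$

Consider the identity $[B_+,L]=[L,B_-]$. The left side contains only powers $\zeta^l$ with $l\leq0$, and the right side only powers with $l\geq-1$. We read the coefficient of $\zeta^0$ from the left side and that of $\zeta^{-1}$ from the right side. The equation $\hbar\,\pd L/\pd t^\mu_d=[B_+,L]$ is then equivalent to
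\begin{equation}\label{eq:hier-r}
\hbar\frac{\pd U}{\pd t^\mu_d}=\frac\zeta r\big[\zeta^{-1}(1+rU),(B_0)_-\big],\qquad
\hbar\frac{\pd A}{\pd t^\mu_d}=\big[(B_0)_+,A\big].
\end{equation}

Both right sides are divisible by $\hbar$, and the first has order at most $-2$. Moreover,
$$\frac\zeta r\,[\zeta^{-1},P]=\frac{(1+\hbar D^{-1}\pd_X)^r-1}{r}\,P=\vartheta P+O(r).$$
Hence \eqref{eq:hier-r} has coefficients in $\mathcal O$ and reduces to \eqref{eq:hier} at $r=0$.

\emph{Step 2: comparison with integer $r$.} For each non-constant monomial in the times other than $X$, choose one time dividing it. The equation \eqref{eq:hier-r} for that time expresses the coefficient of the monomial through coefficients of monomials of lower degree. Starting from the initial values in Theorem~\ref{thm:main1}, this defines a pair $(U,A)$ over $\mathcal O$. Each of its coefficients, as a series in $\mathbf t$ and $\hbar$, is produced by finitely many operations on finitely many monomials $\zeta^lD^i$. The same recursion at $r=0$ proves the uniqueness statement.

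For a large integer $r\in\ep\ZZ$, substitute $\zeta=D^{-r}$ and identify $t^\mu_d$ with $t^{\bar\mu}_d$. The substitution respects $\circ$. On any fixed finite set of monomials it is injective once $r$ is large, and it respects $(\,\cdot\,)_+$ and $\res$.

The substitution sends $e^{\log D+T}$ to the unique $r$-th root of $L$ in $D+\mathfrak m$. So it sends $B$ to $B^{\bar\mu,r}_d$. The initial values also agree with those of Theorem~\ref{thm:witten}. Consequently, each coefficient of our $L$ specializes, for all large $r$, to the corresponding coefficient of the operator in that theorem.

It follows that each coefficient of each equation \eqref{eq:hier-r} holds for all large $r\in\ep\ZZ$. It therefore holds in $\mathcal O$, and $(U,A)|_{r=0}$ solves \eqref{eq:hier}.

In the same way, each coefficient of $\res B$ agrees for large $r$ with the corresponding coefficient of $\pd_X\pd_{t^{\bar\mu}_d}F^r$. Fix the genus and the insertions $\mu_i$. For large $r$, \eqref{eq:deg} shows that $W^r_g(\bar\mu)=0$ unless $\sum\mu_i=2g-2$. By Theorem~\ref{thm:main2}, every coefficient of $F^r$ thus lies in $\mathcal O$, and its value at $r=0$ is the coefficient of $F$. This proves \eqref{eq:twopoint}.

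\emph{Step 3: recovering the integrals.} Write $\la\prod\tau^{\mu_i}_{d_i}\ra_g$ for the integrals in \eqref{eq:F}. Equation \eqref{eq:twopoint} gives all those that contain $\tau^0_0$ and at least one more insertion. Since $\sH_g(0,\mu)=\pi^*\sH_g(\mu)$, the string equation holds, and it gives
$$\Big\la\prod_i\tau^{\mu_i}_{d_i}\Big\ra_g=\Big\la\tau^0_0\,\tau^{\mu_1}_{d_1+1}\prod_{i\geq2}\tau^{\mu_i}_{d_i}\Big\ra_g-\sum_{l\geq2}\Big\la\tau^{\mu_1}_{d_1+1}\prod_{i\geq2}\tau^{\mu_i}_{d_i-\delta_{i,l}}\Big\ra_g.$$
Induction on $d_2+\dots+d_n$ completes the proof. \qed

\subsection{Minimal strata}

\begin{corollary}\label{cor:minimal}
For $g\geq1$,
$$\int_{\Mbar_{g,1}}\sH_g(2g-2)\,\psi^{2g-1}=\frac{-1}{\ep^g(2g-1)}\,[s^{2g}]\Big(1-\frac{s^2}4\Big)^{\frac{1-\ep}2}\exp\Big(-\sum_{l\geq1}\frac{(2g-1)\,s^{2l}}{4^l\,2l\,(2l+1)}\Big).$$
\end{corollary}

\begin{proof}
Put $j=2g-1$ and $y=j\zeta\hbar$. Solving the differential equation that defines the exponential gives
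$$e^{j(\log D+\zeta X)}=e^{j\zeta X}\exp\Big(\frac jy\int_D^{D+y}\log p\,dp\Big).$$
We have $X-\frac\hbar2D^{-1}=D^{-1/2}\circ X\circ D^{1/2}$. So for $\ep=2$ the symbol acquires the extra factor $(D/(D+y))^{1/2}$.

Set $X=0$ and replace $D$ by $D-y/2$, which preserves the residue. In terms of $s=y/D$, the symbol becomes $D^j$ times the exponential in the statement. For $\ep=2$ it is further multiplied by $\big(\frac{1-s/2}{1+s/2}\big)^{1/2}$, whose even part is $(1-s^2/4)^{-1/2}$. Now apply \eqref{eq:twopoint} with $\mu=2g-2$ and $d=2g$ at $\mathbf t=0$, and use the string equation.
\end{proof}

\begin{example}
The first values are as follows.
$$\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccc}
&g=1&g=2&g=3\\\hline
\ep=1&\frac1{24}&\frac1{1920}&\frac{13}{580608}\\
\ep=2&-\frac1{24}&-\frac1{1920}&-\frac{47}{2903040}
\end{array}$$
For $g=1,2$ the stratum is odd, so the two rows differ by a sign. For $g=3$ the even component is the hyperelliptic one, and the half-sum of the two entries is $1/322560$. This agrees with the direct computation on double covers of the line, which gives
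$$\frac1{2\cdot7!}\int_{\Mbar_{0,8}}\Big(\frac{\psi_1}2\Big)^5=\frac1{322560}.$$
\end{example}

\end{document}
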